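# Singularities of minimizers in the unstable obstacle problem and the composite membrane problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all singularities of stable solutions of the unstable obstacle problem in $\mathbb R^3$. They are isolated, and at each of them the free boundary is asymptotic to the cone $x_1^2+x_2^2=2x_3^2$. In particular, the free boundary of an optimal composite membrane in $\mathbb R^3$ is analytic except at finitely many conical points. We show that optimal membranes with singular points exist in every dimension $n\ge3$. For arbitrary solutions in arbitrary dimension, we classify the blow-ups at points of superquadratic growth and prove that they are unique.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open and let $g$ be locally Lipschitz. We study
$$-\Delta u=\chi+g,\qquad \chi:=1_{\{u>0\}},\tag{1.1}$$
the Euler–Lagrange equation of
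$$J(u)=\int \tfrac12|\nabla u|^2-u^+-gu .$$
Solutions lie in $W^{2,p}_{\rm loc}$ for all $p<\infty$. The free boundary $\Gamma=\Omega\cap\partial\{u>0\}$ consists of the regular part $\Gamma^*=\{u=0,\ \nabla u\ne0\}$ and the singular set $\Sigma=\Gamma\setminus\Gamma^*$.

The case $g=0$ is the combustion problem of Monneau and Weiss [MW].

The other main case is the **composite membrane problem**. Given a bounded Lipschitz domain $\Omega$, $\alpha>0$ and $0<m<|\Omega|$, one minimizes the first Dirichlet eigenvalue $\Lambda$ of $-\Delta+\alpha1_D$ over sets $D\subset\Omega$ with $|D|=m$. By [CGIKO], optimal sets exist, and each is a sublevel set $D=\{w\le b\}$ of its positive eigenfunction $w\in C(\overline\Omega)$. Then
$$u=\frac{w-b}{\alpha b}\quad\text{solves (1.1) with}\quad g=\frac{(\Lambda-\alpha)w}{\alpha b}+\alpha u^+,\tag{1.2}$$
and $g=\Lambda/\alpha-1>-1$ on $\Gamma$. In both cases $\Gamma^*$ is analytic [MW, CGK], so the question is to describe $\Sigma$.

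### Previous results

Monneau and Weiss showed that minimizers have $\Sigma=\emptyset$ in the plane and $\dim\Sigma\le n-2$ in general. They also asserted full regularity for $n\geq3$, but Chanillo, Kenig and To [CKT] found a gap in that proof. Singular solutions were first constructed in [AW].

Andersson, Shahgholian and Weiss classified the points of superquadratic growth for $n=2$ [ASW1] and $n=3$ [ASW2]; see also [Mi]. In $\mathbb R^3$ the blow-up is a cross or a circular cone, and they proved that conical singularities exist and are stable. In higher dimensions they treated the crosses [ASW3].

Regularity for the composite membrane is posed as an open problem in [MW]. Chanillo and Kenig [CK] proved $C^{1,1}$ regularity off a set of dimension $n-2$. Full regularity in the plane is proved in [CKT], where higher dimensions are left open. The recent paper [FMP] extends planar regularity and, in penalized problems, the bound $n-2$ to a large class of control problems.

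In $\mathbb R^3$ these results allow minimizers to have a one-dimensional singular set. They do not exclude crosses, homogeneous singularities or, for membranes, cusps and accumulating droplets.

### New results

Put $V=|\nabla u|^{-1}\mathcal H^{n-1}|_{\Gamma^*}$. A solution is **locally stable** if each point of $\Gamma$ has a neighborhood $U$ and a constant $C$ such that
$$\int\phi^2\,dV\le\int|\nabla\phi|^2+C\phi^2\qquad\text{for all }\phi\in C_c^\infty(U).\tag{1.3}$$
Minimizers of $J$ and optimal membranes are locally stable (Lemma 3.1).

**Theorem A.** *Let $n=3$ and let $u$ be a locally stable solution of (1.1) with $g>-1$ on $\Gamma$. Then $\Sigma$ is locally finite. At each $x_0\in\Sigma$, after a rotation,*
$$\frac{u(x_0+rx)}{r^2\log(1/r)}\to\pm\frac{x_1^2+x_2^2-2x_3^2}{6\sqrt3}\quad\text{in }C^1_{\rm loc}\text{ as }r\to0 .\tag{1.4}$$
*Conversely, any solution satisfying (1.4) minimizes $J$ in a ball around $x_0$.*

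**Corollary B.** *Let $n=3$.*

1. *For all $\Omega,\alpha,m$, the free boundary of every optimal composite membrane is analytic except at finitely many points, at each of which (1.4) holds.*
2. *Let $g=0$, let $\Omega$ be bounded, and let $\varphi\in H^1(\Omega)$. For all but countably many $s\in\mathbb R$, every minimizer of $J$ with boundary values $\varphi+s$ has an analytic free boundary.*

For $p,q\ge1$, say that $x_0$ has **type $(p,q)$** if, in suitable orthonormal coordinates $x=(y,z,\xi)\in\mathbb R^p\times\mathbb R^q\times\mathbb R^{n-p-q}$,
$$\frac{u(x_0+rx)}{r^2\log(1/r)}\to c_{p,q}\Big(\frac{|y|^2}p-\frac{|z|^2}q\Big)\ \text{ in }C^1_{\rm loc},\qquad c_{p,q}=\frac{p^{p/2}q^{q/2}}{(p+q)^{(p+q)/2}\,\mathrm B(\frac p2,\frac q2)} .$$
Here $\mathrm B$ is the Beta function. Thus (1.4) means type $(2,1)$ or $(1,2)$.

**Theorem C.** *Let $n\ge2$, let $u$ be any solution of (1.1), and suppose $u(x_0)=|\nabla u(x_0)|=0$. Then either $u(x_0+x)=O(|x|^2)$, or $x_0$ has type $(p,q)$ for some $p,q$.*

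**Theorem D.**

1. *Let $g=0$ and $n=p+q\ge3$. For every large $K$ there is $b\in\mathbb R$ such that (1.1) in $B_1$, with boundary values $K(|y|^2/p-|z|^2/q)-b$, has exactly one solution, and the origin is a point of type $(p,q)$ for it.*
2. *Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a bounded Lipschitz domain. Suppose its first Dirichlet eigenfunction has a nondegenerate saddle point that is the only critical point on its level set. Then for every small $\alpha>0$ there is $m$ for which the optimal membrane is unique and has a point of some type $(p,q)$. In particular, its free boundary is singular and $w\notin C^{1,1}$. Such domains exist for every $n\geq 3$.*

The solution in part 1 is both the minimizer and the maximal solution, so the regularity asserted in [MW] fails for every $n\ge3$. For $n=3$ this strengthens the stable example of [ASW2]. By adding dummy variables, every type with $3\le p+q\le n$ occurs for minimizers, and $\dim\Sigma=n-3$ is possible. We do not prove that $\dim\Sigma\le n-3$ when $n\ge4$.

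The main tool for Theorem A is a new monotonicity inequality for the derivatives of a stable solution (§4). It excludes homogeneous singularities and crosses. Cusps and accumulating droplets are excluded by a calibration modeled on Hélein's proof of the isoperimetric inequality [H]. For Theorem C we follow the quadratic part of $u$ across scales, as in [ASW2], and replace their explicit integrals by a unimodality argument.

We write $\operatorname{avg}$ for a mean value and $u_{x,r}(y)=r^{-2}u(x+ry)$.

## 2. The flow of the Hessian: proof of Theorem C

Let $M(x,r)$ be the traceless part of $\operatorname{avg}_{B_r(x)}D^2u$, and set
$$A(x,r)=M(x,r)-\frac{g(x)}nI,\qquad P_{x,r}(y)=\frac{u(x)}{r^2}+\frac{\nabla u(x)\cdot y}r+\frac12\,y\cdot A(x,r)y .$$
Since $\Delta u$ is locally bounded, $D^2u\in BMO_{\rm loc}$. The John–Nirenberg and Morrey inequalities give, locally uniformly in $x$ and for small $r$,
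$$\|u_{x,r}-P_{x,r}\|_{W^{2,2n}(B_1)}+\|u_{x,r}-P_{x,r}\|_{C^1(\overline B_1)}\le C.\tag{2.1}$$
Moreover, for a.e. $r$,
$$-r\,\partial_rA(x,r)=\operatorname{avg}_{\theta\in S^{n-1}}\ \chi(x+r\theta)\,(n\,\theta\otimes\theta-I)+O(r).\tag{2.2}$$
To see this, take a traceless symmetric $B$ and put $f(r)=\operatorname{avg}_\theta u(x+r\theta)\,\theta\cdot B\theta$. Integration by parts gives $B:A=\frac nr(f'+\frac nrf)$. Hence
$$r\partial_r(B:A)=n\Big(f''+\frac{n-1}rf'-\frac{2n}{r^2}f\Big)=n\operatorname{avg}_\theta\Delta u(x+r\theta)\,\theta\cdot B\theta,$$
which is (2.2).

Applying (2.1) at radius $Lr$ and using (2.2), we see that $u_{x,r}-P_{x,r}$ is also bounded in these norms on each $B_L$, $L\ge1$. Its supremum there is at most $CL^2\log(2L)$.

### The limiting vector field

Let $X$ be a standard Gaussian vector in $\mathbb R^n$. For a symmetric $A\neq0$, let $\rho_A$ be the density of $Z=X\cdot AX$, and put
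$$N(A)=\operatorname{avg}_\theta 1_{\{\theta\cdot A\theta>0\}}(n\,\theta\otimes\theta-I)=\mathbb E\big[1_{\{Z>0\}}(X\otimes X-I)\big].$$
Call $A$ *$\delta$-balanced* if $\lambda_{\max}(A)\ge\delta|A|$ and $\lambda_{\min}(A)\le-\delta|A|$. Traceless matrices are $\delta(n)$-balanced.

**Lemma 2.1.** *Let $A$ be $\delta$-balanced. The constants below depend only on $n$ and $\delta$.*

(a) *$N(A)$ vanishes on $\ker A$. On the eigenspace of an eigenvalue $\lambda\ne0$ it is multiplication by $\lambda k_A(\lambda)$, where*
$$k_A(\lambda)=2\int_0^\infty\rho_A(-2\lambda s)e^{-s}\,ds .$$

(b) *For these eigenvalues, $|A|\,k_A(\lambda)\ge c>0$. If $n=3$ and $\lambda$ is the middle eigenvalue, then $|A|\,k_A(\lambda)\ge c\log(|A|/|\lambda|)$.*

(c) *The set $\{\theta\in S^{n-1}:|\theta\cdot A\theta|\le\varepsilon|A|\}$ has measure at most $C\varepsilon\log(2+1/\varepsilon)$.*

*Proof.* (a) Take $A$ diagonal. Then $N(A)$ is diagonal by symmetry. Weighting by $X_i^2$ turns the $\chi^2_1$ law of $X_i^2$ into the $\chi_3^2$ law. This amounts to adding $2\mathcal E$, with $\mathcal E$ an independent standard exponential variable. So
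$$N_{ii}=\mathbb P(Z+2\lambda_i\mathcal E>0)-\mathbb P(Z>0),$$
and conditioning on $Z$ gives the formula.

(b), (c) Let $|A|=1$. Write $Z=Z_0+Z'$, where $Z_0$ consists of the two terms with extreme eigenvalues. The convolution formula shows that the density of $Z_0$ is at most $C\log(2+1/|z|)$ everywhere, and at least $c\log(2+1/|z|)$ for $|z|\le3$.

The upper bound gives $\mathbb P(|Z|\le\varepsilon)\le C\varepsilon\log(2+1/\varepsilon)$. This implies (c), on restricting to $|X|\le1$.

The lower bound gives $\rho_A\ge c$ on $[-2,2]$. If $n=3$, then $Z'=\lambda X_2^2$, and it gives $\rho_A(z)\ge c\log(1/|\lambda|)$ for $|z|\le2|\lambda|$. This proves (b). ∎

**Proposition 2.2.** *Let $A\ne0$ be traceless, with $N(A)=\beta A$. Then $A$ has exactly one positive and one negative eigenvalue, not counting multiplicity. Hence, after a rotation, $A$ is a positive multiple of $\operatorname{diag}(\frac1pI_p,-\frac1qI_q,0)$.*

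*Proof.* By Lemma 2.1, $k_A(\lambda)=\beta>0$ for every nonzero eigenvalue $\lambda$.

Yamazato's theorem [Y] states that every self-decomposable law on $\mathbb R$ is unimodal. Gamma laws are self-decomposable, and this class is closed under real dilations and convolution. So $\rho=\rho_A$ is nondecreasing to the left of some point and nonincreasing to its right. Since $N(-A)=-N(A)$, we may assume that this point lies in $(-\infty,0]$.

Then $\rho$ is positive, integrable and nonincreasing on $(0,\infty)$. Thus $k_A$ is strictly increasing on $(-\infty,0)$. It follows that there is only one negative eigenvalue, and that $\beta<2\rho(0+)$.

Consequently $\{2\rho>\beta\}$ is a bounded interval containing some $(0,\varepsilon)$. Let $-z_0\le0$ be its left endpoint. The function $\psi(z)=2\rho(-z)-\beta$ satisfies $(z_0-z)\psi(z)\ge0$ for $z>0$. For $\lambda>0$, the equation $k_A(\lambda)=\beta$ is equivalent to
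$$\int_0^\infty\psi(z)\,e^{(z_0-z)/(2\lambda)}\,dz=0 .$$
The left side is strictly decreasing in $\lambda$. So there is only one positive eigenvalue. ∎

### Proof of Theorem C

Let $x_0=0$, and write $A(t)=A(0,e^{-t})$ and $M(t)=M(0,e^{-t})$. By (2.1), $\chi(e^{-t}\theta)$ differs from $1_{\{\theta\cdot A\theta>0\}}$ only where $|\theta\cdot A\theta|\le C$. So (2.2) and Lemma 2.1(c) give
$$\dot A=N(A)+O\Big(\frac{\log|A|}{|A|}+e^{-t}\Big)\tag{2.3}$$
whenever $A$ is $\delta$-balanced and $|A|\ge2$. The same holds with $M$ in place of $A$.

If $M$ is bounded, then $u=O(|x|^2)$ by (2.1). Suppose $M$ is unbounded, and put $\hat M=M/|M|$. On nonzero traceless matrices, $\Phi(M)=\mathbb E(X\cdot MX)^+$ is positive, one-homogeneous and $C^1$, with gradient $N$. Thus $\frac d{dt}|M|$ equals $\Phi(\hat M)$ up to the error in (2.3). It follows that $|M|\asymp t$ for large $t$, and
$$\frac{d\hat M}{dt}=\frac{N^\top(\hat M)}{|M|}+O\Big(\frac{\log t}{t^2}\Big),\qquad N^\top(\hat M):=N(\hat M)-\Phi(\hat M)\hat M.\tag{2.4}$$

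Differentiating the bounded function $\Phi(\hat M)$ shows that $\int^\infty|N^\top(\hat M)|^2\,dt/t<\infty$. Since $\hat M$ is Lipschitz in $\log t$, we get $N^\top(\hat M)\to0$. By Proposition 2.2, the zeros of $N^\top$ on the unit sphere have only finitely many possible spectra. Hence the eigenvalues of $\hat M(t)$ converge.

Let $\Pi(t)=\frac1{2\pi i}\oint(\zeta-\hat M)^{-1}d\zeta$ be the spectral projection onto the eigenvalues that tend to a given limit. The matrix $N^\top(\hat M)$ commutes with $\hat M$, and $\oint(\zeta-\hat M)^{-2}d\zeta=0$. So the first term in (2.4) does not contribute to $\dot\Pi$. Therefore $\Pi$ converges, and
$$|\Pi(t)-\Pi(\infty)|\le C\,\frac{\log t}t.\tag{2.5}$$

Hence $\hat M$ converges to a positive multiple of $A_0=\operatorname{diag}(\frac1pI_p,-\frac1qI_q,0)$, in suitable coordinates. By (2.3), $M/t\to N(A_0)$, and $N(A_0)=\kappa A_0$ by Lemma 2.1(a) and tracelessness. Taking the trace over the first block gives
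$$\kappa=\mathbb E\big((p+q)W-p\big)^+=2c_{p,q},$$
where $W$ has the $\mathrm{Beta}(\frac p2,\frac q2)$ law. Now (2.1) completes the proof. ∎

**Lemma 2.3.** *Let $n=3$, let $0$ have type $(1,1)$, and let $e$ be a unit vector in $\ker A_0$. Then $|A(t)e|\le C\log t$ for large $t$.*

*Proof.* The middle eigenvalue $\lambda(t)$ of $M(t)$ is $o(t)$. By (2.3) and Lemma 2.1, for a.e. large $t$,
$$\frac d{dt}|\lambda|\ge\frac3t|\lambda|-C\,\frac{\log t}t.$$
Integrating $\frac d{dt}(t^{-3}|\lambda|)$ from $t$ to $\infty$ gives $|\lambda|\le C\log t$. Now use (2.5). ∎

## 3. Stability

In §§3–6 we assume $n=3$.

**Lemma 3.1.** *Minimizers of $J$, and the functions (1.2) associated with optimal membranes, are locally stable.*

*Proof.* Put $\mathcal B(s,a)=(s+a)^+-s^+-a1_{\{s>0\}}$. Then
$$0\le\mathcal B(s,a)\le(|a|-|s|)^+,\qquad\int_{\mathbb R}\mathcal B(s,a)\,ds=\frac{a^2}2.\tag{3.1}$$
Let $\phi\in C_c^\infty(\Omega)$ and $a_\varepsilon\to a$. Using $u$ as a coordinate near compact subsets of $\Gamma^*$ gives
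$$\liminf_{\varepsilon\to0}\varepsilon^{-2}\int\mathcal B\big(u,\varepsilon(\phi-a_\varepsilon)\big)\ge\frac12\int(\phi-a)^2\,dV.\tag{3.2}$$
For a solution,
$$J(u+\phi)-J(u)=\int\tfrac12|\nabla\phi|^2-\mathcal B(u,\phi).\tag{3.3}$$
So minimizers satisfy (1.3).

For an optimal membrane put $\mathcal Q(\phi)=\int|\nabla\phi|^2+(\alpha1_D-\Lambda)\phi^2$, and let $\tilde w=w+\varepsilon\phi$. There are a level $\tilde b=b+\varepsilon a_\varepsilon$ with $|a_\varepsilon|\le\|\phi\|_\infty$ and a set $\tilde D$ of measure $m$ such that $\{\tilde w<\tilde b\}\subset\tilde D\subset\{\tilde w\le\tilde b\}$. Optimality gives
$$0\le\varepsilon^2\mathcal Q(\phi)+\alpha\int(1_{\tilde D}-1_D)(\tilde w^2-\tilde b^2)=\varepsilon^2\mathcal Q(\phi)-\alpha\int(\tilde w+\tilde b)\,\mathcal B\big(w-b,\varepsilon(\phi-a_\varepsilon)\big).$$
By (3.2), for every $\phi$ there is therefore a constant $a$ with
$$\int(\phi-a)^2\,dV\le\mathcal Q(\phi).\tag{3.4}$$

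Fix $x_0\in\Gamma$. Hopf's lemma in $\{w>b\}$ shows that $\Gamma^*\neq\emptyset$. So there is a compact $\Gamma_0\subset\Gamma^*\setminus\{x_0\}$ with $V(\Gamma_0)>0$. Points have zero capacity. Hence we can choose $\phi$ equal to $1$ near $x_0$ and to $0$ on $\Gamma_0$, with $\mathcal Q(\phi)<V(\Gamma_0)/4$. Then $|a|<\frac12$ in (3.4), and so $V$ is finite near $x_0$.

Suppose every ball around $x_0$ supports a function $\phi$ with $\int\phi^2dV>\mathcal Q(\phi)$. By zero capacity we may take these functions to vanish near $x_0$, so two of them have disjoint supports. A nontrivial linear combination of these two has $\int\phi\,dV=0$, and it violates (3.4). Thus (1.3) holds near $x_0$. ∎

**Lemma 3.2.** *If $u$ is locally stable, then $\chi\in BV_{\rm loc}$ and $D\chi=\nabla u\,V$.*

*Proof.* The identity is clear away from $\Sigma$, and $V$ is locally finite. Let $v=\partial_eu$. On the open set $\{v\ne0\}$ we have $-\Delta v=vV+\partial_eg$. Test this equation with $\eta\min\{(\pm v-\delta)^+/\delta,1\}$, where $0\le\eta\in C_c^\infty(\Omega)$, and let $\delta\to0$. We obtain
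$$\Delta v^\pm\ge-v^\pm V-|\partial_eg|\quad\text{in }\Omega.$$
So $\Delta v$, and hence $\partial_e\chi$, is a Radon measure.

By De Giorgi's structure theorem, it remains to show that no point of $\Sigma$ lies on the reduced boundary of $\{u>0\}$. At such a point, say $0$, we would have $\chi(r\,\cdot)\to1_{\{x_1>0\}}$ after a rotation. This is impossible at a point of type $(p,q)$, so $u=O(|x|^2)$ by Theorem C.

A subsequence of $u_{0,r}$ then converges to a function $U$. By Liouville's theorem, $U=P-\frac12(x_1^+)^2$ with $P$ a quadratic form. Since $U\le0$ on $\{x_1<0\}$, we have $P\le0$ everywhere. This contradicts $U\ge0$ on $\{x_1>0\}$. ∎

From now until the end of the proof of Proposition 6.1, $u$ is locally stable and $0\in\Sigma$. After rescaling, we assume that (1.3) holds in $B_2$. In particular, $V(B_r)\le Cr$ for $r\le1$.

We use stability in its Birman–Schwinger form. Apply (1.3) to $\eta\phi$, with $\eta$ a cutoff equal to $1$ on $B_1$, and use $\int|\nabla(\eta\phi)|^2=\int\eta^2|\nabla\phi|^2-\phi^2\eta\Delta\eta$. This gives $\kappa>0$ such that
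$$\int_{B_1}\phi^2\,dV\le\int|\nabla\phi|^2+\kappa^2\phi^2\qquad\text{for all }\phi\in C_c^\infty(\mathbb R^3).$$
So the restriction map $\iota:H^1(\mathbb R^3)\to L^2(B_1,V)$ is a contraction when $H^1$ carries the norm on the right. The operator $\mathcal T=\iota\iota^*$ satisfies
$$\mathcal Th(x)=\int_{B_1}e^{-\kappa|x-y|}G(x-y)h(y)\,dV(y),\qquad0\le\mathcal T\le I,\tag{3.5}$$
where $G(x)=1/(4\pi|x|)$.

## 4. A monotonicity inequality

Fix a unit vector $e$ and a cutoff $\eta\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. Put
$$v=\eta\,\partial_eu,\qquad\mu=vV=\eta\,\partial_e\chi,\qquad m_j=e^{2j}\,|\mu|\big(\{e^{-j-1}<|x|\le e^{-j}\}\big)\quad(j\ge0).$$
By (2.1) and (2.2), $|v|\le C|x|\log(2/|x|)$. Hence $m_j\le C(1+j)$.

We have $-\Delta v=\mu+F$ with $F\in L^6$ compactly supported, so $G*F\in C^{1,1/2}$. Since $v(0)=0$, there is $\ell_0\in\mathbb R^3$ such that
$$v(x)=\ell_0\cdot x+\frac1{4\pi}\int\Big(\frac1{|x-y|}-\frac1{|y|}\Big)d\mu(y)+O(|x|^{3/2}).\tag{4.1}$$
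This holds wherever $G*|\mu|$ is finite. In particular it holds Lebesgue-a.e. and, by (3.5), $V$-a.e.

Define the slope of $v$ at scale $e^{-t}$ by
$$\ell(t)=\ell_0+\frac1{4\pi}\int_{|y|>e^{-t}}\frac y{|y|^3}\,d\mu(y),\qquad t\in\mathbb R.$$
For $r=e^{-t}<\frac12$, Newton's theorem gives
$$\operatorname{avg}_{B_r}\nabla v=\ell(t)+\frac1{4\pi r^3}\int_{\overline B_r}y\,d\mu+O(r^{1/2}).$$
The middle term is bounded, by integration by parts, because $\mu=\partial_e\chi$ there. Hence
$$\ell(t)=A(t)e+O(1).\tag{4.2}$$

For $\varepsilon>0$ and $\tau\ge1$, put
$$\zeta(x)=e^{-\varepsilon|\log(1/|x|)-\tau|},\qquad\omega=\zeta\,|x|^{-3/2},\qquad h=\omega|v|\in L^2(B_1,V),$$
$$Y(\tau)=\int_{\mathbb R}e^{-2\varepsilon|t-\tau|}|\ell(t)|^2dt,\qquad S(\tau)=\sum_{j\ge0}e^{-2\varepsilon|j-\tau|}m_j^2 .$$
Unlabeled norms and inner products are those of $L^2(B_1,V)$.

**Proposition 4.1.** *There are absolute constants $\varepsilon\in(0,\frac18)$ and $c>0$ such that*
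$$Y'(\tau)\ge\|h-\mathcal Th\|^2+c\,S(\tau)-Ce^{-2\varepsilon\tau},\tag{4.3}$$
*with $C$ independent of $\tau$.*

*Proof.* **Step 1: an identity.** We have $Y'(\tau)=\int e^{-2\varepsilon|t-\tau|}\,d|\ell|^2(t)$. Expanding $|\ell|^2$ gives
$$2\pi Y'=\int\omega^2\,\ell_0\cdot x\,d\mu+\frac1{8\pi}\iint\zeta^2(x\wedge y)\frac{x\cdot y}{|x|^3|y|^3}\,d\mu\,d\mu,$$
where $x\wedge y$ is whichever point has smaller norm.

Now insert (4.1) into $\|h\|^2=\int\omega^2v\,d\mu$, symmetrize, and subtract. Since $\zeta\le e^{-\varepsilon\tau}|x|^{-\varepsilon}$, the remainder in (4.1) contributes $O(e^{-2\varepsilon\tau})$. We obtain
$$2\pi Y'=\|h\|^2-\frac1{8\pi}\iint\mathcal K\,d\mu\,d\mu+O(e^{-2\varepsilon\tau}),\tag{4.4}$$
where $\mathcal K$ is symmetric and, for $|x|\le|y|$,
$$\mathcal K=\omega^2(x)\Big(\frac1{|x-y|}-\frac1{|y|}-\frac{x\cdot y}{|y|^3}\Big)+\omega^2(y)\Big(\frac1{|x-y|}-\frac1{|x|}\Big).$$
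All these integrals converge absolutely: use (3.5) where $|x|\asymp|y|$, and $m_j\le C(1+j)$ elsewhere.

**Step 2: the kernel.** We claim that, for small $\varepsilon$,
$$|\mathcal K|\le\omega(x)\omega(y)\Big(\frac2{|x-y|}-\frac1{8\max(|x|,|y|)}\Big).\tag{4.5}$$
Put $s=|x|/|y|\le1$, $d=|x-y|/|y|\in[1-s,1+s]$, and $\beta=\zeta(x)/\zeta(y)\in[s^\varepsilon,s^{-\varepsilon}]$. Then
$$\frac{|y|\,\mathcal K}{\omega(x)\omega(y)}=\beta a_1+\beta^{-1}a_2,$$
where
$$a_1=s^{-3/2}\Big(\frac1d-1-\frac{1+s^2-d^2}2\Big),\qquad a_2=s^{3/2}\Big(\frac1d-\frac1s\Big).$$
We have $a_1+a_2=s^{-3/2}p(d)/d$, with
$$p(d)=1+s^3-\tfrac32(1+s^2)d+\tfrac12d^3 .$$
The function $p$ is convex on $(0,\infty)$, with $p(1-s)=2s^3$ and $p(1+s)=0$. Hence
$$p(d)\le s^2(1+s-d)\le s^2(2-d).$$
Its minimum is $1+s^3-(1+s^2)^{3/2}\ge-\frac32s^2$. Since $d\le2$, these two bounds give $|p(d)|\le s^2(2-d/4)$. Therefore
$$|a_1+a_2|\le\frac2d-\frac14 .$$

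If $s\le\frac12$, then $|a_i|\le Cs^{1/2}$ and $|\beta^{\pm1}-1|\le\varepsilon s^{-\varepsilon}\log(1/s)$. If $s\ge\frac12$, then $|a_i|\le C/d$ and $|\beta^{\pm1}-1|\le C\varepsilon(1-s)\le C\varepsilon d$. In both cases $\beta a_1+\beta^{-1}a_2=a_1+a_2+O(\varepsilon)$. This proves (4.5).

**Step 3: stability.** Note that $\omega|\mu|=hV$ and $\int\omega\,d|\mu|\le Ce^{-\varepsilon\tau}$. The kernel of $\mathcal T$ differs from $G$ by at most $\kappa/4\pi$. So (4.4) and (4.5) give
$$2\pi Y'\ge\langle h,h-\mathcal Th\rangle+\frac1{64\pi}\iint\frac{\omega(x)\omega(y)}{\max(|x|,|y|)}\,d|\mu|\,d|\mu|-Ce^{-2\varepsilon\tau}.$$
Keeping only pairs $x,y$ in the same annulus shows that the double integral is at least $cS$. Also $I-\mathcal T\ge(I-\mathcal T)^2$ by (3.5). This is (4.3) for $2\pi Y$. We absorb the harmless factor $2\pi$ into the definition of $Y$, here and in the statement. ∎

We fix this $\varepsilon$ from now on.

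## 5. Stable solutions have no crosses

**Proposition 5.1.** *The origin does not have type $(1,1)$.*

The planar instability argument of [MW] does not apply directly, because the two sheets could separate along the axis. We use (4.3) to show that they stay extremely close to crossing.

*Proof.* Suppose the origin has type $(1,1)$ with axis $e=e_3$, and write $x=(x',x_3)$. By (4.2) and Lemma 2.3,
$$Y(\tau)=O(\log^2\tau).\tag{5.1}$$

**Step 1: a lower bound for $Y'$.** Let $r=e^{-\tau}$ be small. Put
$$Z_r=\{r/2<|x'|<r,\ |x_3|<r\},\qquad\Gamma_r=\Gamma\cap Z_r.$$
We know that $u_{0,r}/\tau\to c_{1,1}(x_1^2-x_2^2)$ in $C^1_{\rm loc}$. So $\Gamma_r/r$ consists of four $C^1$ graphs converging to pieces of the planes $x_1=\pm x_2$, and $|\nabla u|\asymp r\tau$ on $\Gamma_r$. With averages taken with respect to area, it follows that for all $\xi,y\in\mathbb R^3$,
$$\operatorname{avg}_{x\in\Gamma_r}|\xi\cdot x|\ge cr|\xi|,\qquad\operatorname{avg}_{x\in\Gamma_r}\frac1{|x-y|}\le\frac C{\max(r,|y|)}.\tag{5.2}$$

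The average over $x\in\Gamma_r$, or over $x\in B_{2r}$, of
$$\Big|\frac1{|x-y|}-\frac1{|y|}-1_{\{|y|>r\}}\frac{x\cdot y}{|y|^3}\Big|$$
is at most $C\min(|y|^{-1},r^2|y|^{-3})$. So for either average, (4.1) gives
$$\operatorname{avg}|v-\ell(\tau)\cdot x|\le Cr\sum_je^{-|j-\tau|}m_j+Cr^{3/2}\le Cr\,(S^{1/2}+r^{1/2}).\tag{5.3}$$
Similarly, by (5.2),
$$\operatorname{avg}_{\Gamma_r}\mathcal Th\le Cr^{-1/2}\sum_je^{-|j-\tau|/2}m_j\le Cr^{-1/2}S^{1/2}.$$
On $\Gamma_r$ we have $\mathcal H^2\le Cr\tau\,V$, and so
$$\operatorname{avg}_{\Gamma_r}|h-\mathcal Th|\le Cr^{-1/2}\tau^{1/2}\|h-\mathcal Th\| .$$
Also $h\asymp r^{-3/2}|v|$ on $\Gamma_r$. Combining these estimates with the first inequality in (5.2) gives
$$|\ell(\tau)|^2\le C\big(\tau\|h-\mathcal Th\|^2+S+e^{-\tau}\big).\tag{5.4}$$

Next, $|\ell(t)-\ell(\tau)|\le C\sum m_j$, where the sum runs over those $j$ for which $[j,j+1]$ meets the interval between $t$ and $\tau$. Young's convolution inequality therefore gives
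$$\int e^{-2\varepsilon|t-\tau|}|\ell(t)-\ell(\tau)|^2dt\le CS(\tau).\tag{5.5}$$
So $Y$ is also bounded by the right side of (5.4). By (4.3), for large $\tau$,
$$Y'\ge\frac c\tau\,Y-Ce^{-2\varepsilon\tau}.$$

**Step 2: exponential decay.** By (5.1), $\tau^{-c}Y\to0$. Integrating $(\tau^{-c}Y)'$ from $\tau$ to $\infty$ gives $Y\le Ce^{-2\varepsilon\tau}$.

Since $S$ varies by a bounded factor on unit intervals, integrating (4.3) over $[\tau,\tau+1]$ gives $S\le Ce^{-2\varepsilon\tau}$. Then $|\ell(\tau)|\le Ce^{-\varepsilon\tau}$ by (5.5). Finally (5.3) yields
$$\int_{B_{2r}}|\partial_3u|\le Cr^{4+\varepsilon}.\tag{5.6}$$

**Step 3: instability.** Let $|z|\le r$ and $r^{1+\varepsilon/5}\le s\le r^{1+\varepsilon/10}$. By (5.6),
$$\int_{B_{4s}}|u(x+ze_3)-u(x)|\,dx\le Cr^{5+\varepsilon}\le Cs^5 .$$
So $u_{ze_3,s}-u_{0,s}$ is bounded in $L^1(B_4)$. Its Laplacian is bounded, so it is bounded in $C^1(B_2)$. Hence $u_{ze_3,s}/\log(1/s)$ is uniformly $C^1$-close to $c_{1,1}(x_1^2-x_2^2)$. It follows that
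$$V(ze_3+Z_s)\ge cs/\tau .$$

Sum over $z\in2s\mathbb Z\cap[-r,r]$ and over the dyadic $s$ in the above range, of which there are at least $c\tau$. The sets $ze_3+Z_s$ are disjoint, so
$$V\big(\{|x'|<r^{1+\varepsilon/10},\ |x_3|<2r\}\big)\ge cr.$$

On the other hand, consider
$$\phi=\min\Big\{1,\frac{10}{\varepsilon\tau}\log^+\frac r{|x'|}\Big\}\,\eta_0(x_3/r),$$
where $\eta_0\in C_c^\infty(\mathbb R)$ equals $1$ on $[-2,2]$. This function equals $1$ on the tube above, and $\int|\nabla\phi|^2+C\phi^2\le Cr/\tau$. For large $\tau$ this contradicts (1.3). ∎

## 6. Stable solutions have no singular points of quadratic growth

**Proposition 6.1.** *If $g(0)>-1$, then $u$ is not $O(|x|^2)$ at the origin.*

*Proof.* Suppose $u=O(|x|^2)$. Put $\Theta(x,r)=\operatorname{avg}_{B_r(x)}\chi$.

**Step 1: the positive set has density zero.** By (2.1) and (4.2), $Y$ is bounded for every $e$. So (4.3) gives $\int^\infty S\,d\tau<\infty$, that is, $\sum m_j^2<\infty$. Hence $r^{-2}|D\chi|(B_r)\to0$.

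By the relative isoperimetric inequality and continuity in $r$, $\Theta(0,r)$ tends to $0$ or to $1$. In the second case a limit $U$ of $u_{0,r}$ would satisfy $U\ge0$, $U(0)=0$ and $-\Delta U=1+g(0)>0$, which is impossible. So $\Theta(0,r)\to0$.

**Step 2: compactness.** Suppose that $x_k\to0$, $u(x_k)\ge0$, $s_k\to0$, and $\Theta(x_k,Ls_k)\to0$ for every $L\ge1$. We claim that along a subsequence
$$A(x_k,s_k)\to B\le0,\qquad u_{x_k,s_k}\to\tfrac12\,y\cdot By\quad\text{in }W^{2,6}_{\rm loc}.\tag{6.1}$$

Write $u_{x_k,s_k}=P_k+R_k$ with $P_k=P_{x_k,s_k}$. Then $\Delta R_k\to0$ in $L^6_{\rm loc}$. By the bounds in §2 and Liouville's theorem, a subsequence of $R_k$ converges in $W^{2,6}_{\rm loc}$ to a harmonic polynomial of degree at most $2$. Its value, gradient and Hessian at $0$ vanish by the definition of $P_k$. So $R_k\to0$.

If $P_k$ were unbounded, normalization would give a nonzero harmonic polynomial $P\le0$ with $P(0)\ge0$. This is impossible. So a subsequence of $P_k$ converges to a polynomial $P\le0$ with $P(0)=0$. This proves (6.1).

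**Step 3: choice of scales.** Since $0\in\Gamma$, Step 1 lets us choose $x_k\in\{u>0\}$ so that $d_k=|x_k|$ satisfies $kd_k\to0$ and $\Theta(x_k,s)<1/k$ for $d_k\le s\le kd_k$. Let $r_k$ be the largest radius below $d_k$ with $\Theta(x_k,r_k)=1/k$.

Step 2 applies to the balls $B_s(0)$ as $s\to0$, and to the balls $B_s(x_k)$ with $r_k\le s\le d_k$ as $k\to\infty$. Let $\lambda(x,s)$ be the largest eigenvalue of $A(x,s)$, and fix $\delta>0$. For these balls, with $s$ small or $k$ large respectively, (6.1) and (2.2) show that
$$\lambda(x,s)\le-\delta\ \Longrightarrow\ u<0\text{ on }\partial B_s(x)\ \Longrightarrow\ |\partial_sA(x,s)|\le C.\tag{6.2}$$

If $\lambda(0,s)\le-2\delta$ for a sufficiently small $s$, then (6.2) keeps $\lambda(0,\cdot)\le-\delta$ at all smaller radii. Then $u<0$ in a punctured neighborhood of $0$, contradicting $0\in\Gamma$. Hence $\lambda(0,s)\to0$.

Applying (6.1) to $u_{0,d_k}$ gives $A(x_k,d_k)-A(0,d_k)\to0$, so $\lambda(x_k,d_k)\to0$. Now (6.2) gives $\lambda(x_k,r_k)\ge-\delta-Cd_k$ for large $k$. As $\delta$ is arbitrary, after passing to a subsequence and rotating we have
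$$U_k:=u_{x_k,r_k}\to\tfrac12\,y\cdot By\ \text{ in }W^{2,6}_{\rm loc},\qquad Be_3=0 .$$
By the choice of $r_k$, the sets $E=E_k=\{U_k>0\}\cap B_2$ satisfy
$$0<|E|\le8\,|E\cap B_1|\to0.\tag{6.3}$$

**Step 4: an upper bound from stability.** Fix $\gamma\in(0,1)$ and put $L=\operatorname{diag}(\gamma,\gamma,1)$. Let $\eta\in C_c^\infty(B_2)$ satisfy $0\le\eta\le1$ and $\eta=1$ on $B_1$. In the rest of the proof, $\chi$ and $V$ refer to $U_k$, and limits are taken as $k\to\infty$ with $\gamma$ fixed. Put
$$\mathbf v=\eta L\nabla U_k,\qquad\sigma=\mathbf vV=\eta L\,D\chi,\qquad I_0=\iint G(x-y)\,d\sigma(x)\cdot d\sigma(y).$$
Rescaling (3.5) and applying it to $|\mathbf v|$ gives
$$\iint G(x-y)\,d|\sigma|\,d|\sigma|\le(1+o(1))\int\mathbf v\cdot d\sigma .$$

By Step 3, $-\Delta\mathbf v-\sigma\to-\Delta(\eta LBy)$ in $L^6$. Hence $\mathbf v=G*\sigma+\mathbf w$, with $\mathbf w\to\eta LBy$ in $C^1$. Since $L^2B=\gamma^2B$,
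$$\int\mathbf w\cdot d\sigma=-\int_E\operatorname{div}(\eta L\mathbf w)\le(C_1\gamma^2+o(1))|E|,$$
where $C_1$ does not depend on $\gamma$. Thus
$$\iint G\,d|\sigma|\,d|\sigma|\le(1+o(1))\big(I_0+C_1\gamma^2|E|+o(|E|)\big).\tag{6.4}$$

**Step 5: a lower bound by calibration.** Put $\nu(z)=L^{-1}z/|L^{-1}z|$. The matrix $I-2\nu\otimes\nu$ is orthogonal. So, with $G$ and $\nu$ evaluated at $x-y$,
$$\iint G\,d|\sigma|\,d|\sigma|\ge I_0-2\iint G\;(\nu\cdot d\sigma(x))(\nu\cdot d\sigma(y)).\tag{6.5}$$

Let $f=\eta\chi$. In both terms on the right we may replace $\sigma$ by $L\,Df$, with an error $O(|E|^{4/3})$. Indeed, $L\,Df-\sigma=\chi L\nabla\eta$ is bounded by $C1_E$. Its convolution with a kernel that is homogeneous of degree $-1$ and smooth off the origin has $C^1(B_2)$ norm $O(|E|^{1/3})$. One integration by parts then gives the claim. In particular, Plancherel's theorem gives
$$I_0\le\int f^2+o(|E|)\le(1+o(1))|E|.$$

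Put $k_0(z)=G(z)/|L^{-1}z|^2$, which is homogeneous of degree $-3$. In the sense of distributions,
$$\partial_j(k_0z_iz_j)=k_0z_i,\qquad\partial_i(k_0z_i)=a_\gamma\delta_0,$$
where
$$a_\gamma=\int_{S^2}k_0=\gamma^2\int_0^1\frac{ds}{1-(1-\gamma^2)s^2}\ge\gamma^2\log\frac1\gamma .$$
Therefore
$$\iint G\;(\nu\cdot L\,Df(x))(\nu\cdot L\,Df(y))=-a_\gamma\int f^2 .$$
This identity holds for smooth $f$ by integration by parts. It extends to our $f$ by mollification, since $|Df|$ has finite Newtonian energy by Step 4.

Comparing (6.4) with (6.5), and using (6.3), we get
$$\tfrac14\gamma^2\log(1/\gamma)\,|E|\le\big(C_1\gamma^2+o(1)\big)|E| .$$
This is false if $\gamma$ is small and $k$ is large. ∎

### Proof of Theorem A, first part

By Theorem C and Propositions 5.1 and 6.1, every $x_0\in\Sigma$ has type $(1,2)$ or $(2,1)$. This is (1.4). It implies that, near $x_0$,
$$|u(x_0+x)|\le C|x|^2\log\frac1{|x|},\qquad|\nabla u(x_0+x)|\ge c|x|\log\frac1{|x|}.\tag{6.6}$$
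So the relatively closed set $\Sigma$ is discrete, and hence locally finite. The converse statement is proved in §7. ∎

### Proof of Corollary B

Part 1 follows from Lemma 3.1 and Theorem A, since $\Gamma$ is a compact subset of $\Omega$.

For part 2, choose for each exceptional $s$ a minimizer $u_s$ with a singular point $x_s$. Let $s<s'$. The energies of $\min(u_s,u_{s'})$ and $\max(u_s,u_{s'})$ add up to $J(u_s)+J(u_{s'})$. So $\min(u_s,u_{s'})$ is a minimizer, and hence a solution. Then $u_{s'}-\min(u_s,u_{s'})$ is superharmonic with boundary value $s'-s$. Thus $u_{s'}>u_s$, and the points $x_s$ are distinct.

Now fix $s$ and let $s'\ne s$. The function $W=|u_{s'}-u_s|$ is positive, with $|\Delta W|\le1$. Hence
$$|\nabla W(x)|\le C\big(W(x)/R+R\big)\quad\text{whenever }B_R(x)\subset\Omega.$$
At $x=x_{s'}$ we have $W=|u_s|$ and $|\nabla W|=|\nabla u_s|$. Suppose $d=|x_{s'}-x_s|$ is small, and take $R=d\sqrt{\log(1/d)}$. Then (6.6) for $u_s$ gives
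$$c\log(1/d)\le C\sqrt{\log(1/d)},$$
with constants independent of $s'$. So $d$ is bounded below. The points $x_s$ therefore form a discrete set, which is countable. ∎

## 7. Singular minimizers

In this section $n\ge3$.

**Lemma 7.1.** *Let $U\ni0$ be open and $u\in C^1(U)$. Let $X$ be a locally Lipschitz vector field on $U\setminus\{0\}$ such that*
$$X\cdot\nabla u\ge1,\qquad|x||X|+|x|^2|\operatorname{div}X|\le\delta .$$
*Then $\int(|\phi|-|u|)^+\le C_n\delta\int|\nabla\phi|^2$ for all $\phi\in H_0^1(U)$.*

*If in addition $U$ is bounded, $u\in H^1(U)$ solves (1.1), and $4C_n\delta<1$, then $u$ minimizes $J$ and is the only solution with its boundary values.*

*Proof.* By density we may assume $\phi\in C_c^\infty(U\setminus\{0\})$. Let $H(s,a)=\int_0^s(a-|t|)^+dt$ for $a\geq0$. Then $|H|\le a^2/2$ and $|\partial_aH|\le a$. Hence
$$\int(|\phi|-|u|)^+\le\int X\cdot\big(\nabla[H(u,|\phi|)]-\partial_aH\,\nabla|\phi|\big)\le\delta\int\Big(\frac{\phi^2}{2|x|^2}+\frac{|\phi||\nabla\phi|}{|x|}\Big).$$
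Hardy's inequality gives the first claim. Minimality follows from (3.1) and (3.3).

If $u+\phi$ is another solution, then
$$\int|\nabla\phi|^2\le\int|\phi|\,1_{\{|u|\le|\phi|\}}\le\int(2|\phi|-|u|)^+\le4C_n\delta\int|\nabla\phi|^2 .$$
So $\phi=0$. ∎

We obtain such vector fields as follows. Suppose that symmetric matrices $A(r)$ satisfy
$$\|A(r)^{-1}\|\le\frac1K,\qquad r|A'(r)|\le K,\qquad|\nabla u(x)-A(|x|)x|\le\frac K2|x|.\tag{7.1}$$
Then $X=2A(|x|)^{-1}x/|x|^2$ is admissible in Lemma 7.1, with $\delta=C/K$.

At a point of type $(p,q)$ with $p+q=n$, the matrix $A(0,r)/\log(1/r)$ has an invertible limit. By (2.1) and (2.2), condition (7.1) then holds in a small ball with $K$ as large as we wish. **This proves the converse in Theorem A.**

**Lemma 7.2.** *Let $u$ solve (1.1), with $u(0)=|\nabla u(0)|=0$. Suppose that for $r\le r_0$, (2.1) holds at $0$ with constant $C_0$, and (2.2) holds with error at most $C_0r/r_0$. Suppose also that $A(0,r_0)$ is indefinite and that the moduli of its eigenvalues lie in $[K,LK]$, where $K\ge K_0(n,L,C_0)$.*

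*Then all eigenvalues of $A(0,r)$ have modulus at least $K/2$ for $r\le r_0$, and $0$ has type $(p,q)$ for some $p,q$.*

*Proof.* Let $t=\log(r_0/r)$, and let $\sigma(t)$ be the least modulus of an eigenvalue of $A$. The trace of $A$ is constant, with modulus at most $nLK$. So as long as $\sigma\ge K/2$, the matrix $A$ is $\delta(n,L)$-balanced. During this time, (2.3), Lemma 2.1 and first-order perturbation of eigenvalues give, for a.e. $t$,
$$\dot\sigma\ge\frac{c\sigma-C\log|A|}{|A|}-Ce^{-t},\qquad\frac d{dt}\log|A|\le\frac C{|A|}.$$
For a suitable $C_2$ and large $K$, the function $y=\sigma-C_2\log|A|$ therefore satisfies
$$\dot y\ge\frac{c\,y}{|A|}-Ce^{-t},\qquad y(0)\ge\frac78K.$$
By continuity, $\sigma\ge y\ge\frac34K$ for all $t$. If $A$ were bounded, this differential inequality would force $y\to\infty$, which is absurd. So $A$ is unbounded, and Theorem C applies. ∎

Below, $\beta_j(s)=\min(js^+,1)$. Choosing the level by a fixed point argument is an idea from [AW].

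### Proof of Theorem D(1)

Let $Q=|y|^2/p-|z|^2/q$. Schauder's theorem, applied among $O(p)\times O(q)$-invariant functions, gives a solution of
$$-\Delta\psi=\beta_j\big(KQ+\psi-\psi(0)\big)\ \text{ in }B_1,\qquad\psi=0\ \text{ on }\partial B_1 .$$
These functions are bounded in $W^{2,2n}(B_1)$, independently of $j$ and $K$. Let $j\to\infty$ along a subsequence, and put $u=KQ+\psi-\psi(0)$.

Then $-\Delta u=\chi$, because $\Delta u=0$ a.e. on $\{u=0\}$. Also $u(0)=0$, and $\nabla u(0)=0$ by symmetry.

The constants in (2.1) and (2.2) do not depend on $K$, and $A(0,\frac12)=KD^2Q+O(1)$. So Lemma 7.2 applies for large $K$. By symmetry and continuity, $A(0,r)$ is a positive multiple of $D^2Q$. Hence the type of the origin is $(p,q)$.

Finally, $A(r)=A(0,\min(r,\frac12))$ satisfies (7.1) in $B_1$, with $cK$ in place of $K$. Lemma 7.1 gives uniqueness. ∎

### Proof of Theorem D(2)

Let $\varphi_1$ be the $L^2$-normalized first eigenfunction of $\Omega$, and let $x_*$ be the saddle point. Put $H_*=D^2\varphi_1(x_*)$ and $b_*=\varphi_1(x_*)$. Constants below are independent of small $\alpha$.

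**Step 1: construction.** For measurable $0\le h\le1$, let $w_h>0$ be the normalized ground state of $-\Delta+\alpha h$. The spectral gap and elliptic estimates give
$$w_h=\varphi_1+\alpha\psi_h,\qquad\|\psi_h\|_\infty+\|\Delta\psi_h\|_\infty\le C.\tag{7.2}$$
Consider the map
$$(h,\xi)\mapsto\big(1-\beta_j(w_h-w_h(\xi)),\ \ \xi-H_*^{-1}\nabla w_h(\xi)\big)$$
on $\{h\in L^2(\Omega):0\le h\le1\}\times\overline B_{\sqrt\alpha}(x_*)$. It is continuous and compact. Its second component is $x_*+O(\alpha)$, so it maps this set into itself and has a fixed point.

Let $j\to\infty$. We obtain a ground state $w=w_h$, with eigenvalue $\Lambda$, and a critical point $\xi$ of $w$. With $b=w(\xi)$, we have $h=1_{\{w<b\}}$ off $\{w=b\}$. Since $-\Delta w\ge(\Lambda-\alpha)w>0$, the set $\{w=b\}$ is null. So $h=1_D$ with $D=\{w\le b\}$. Put $m=|D|$, and define $u$ by (1.2).

**Step 2: the point $\xi$ is singular.** Fix a small $r_1>0$. By (7.2), for $r\le r_1$, estimate (2.1) holds at $\xi$ with constant $C(1+r/\alpha)$, and (2.2) holds with error $Cr/\alpha$. Moreover,
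$$\alpha b\,A(\xi,r)=H_*+O(r+\sqrt\alpha)\qquad\text{for }\alpha\le r\le r_1 .$$
Lemma 7.2, with $r_0=\alpha$ and $K\asymp1/\alpha$, shows that $\xi$ has some type $(p,q)$. Together with the last formula, it also shows that (7.1) holds in $B_{r_1}(\xi)$ with $K=c/\alpha$, provided $r_1$ is small.

**Step 3: a global inequality.** Let $U=\{|\varphi_1-b_*|<2\delta_0\}$. Choose $\delta_0$ so small that $U\Subset\Omega$ and $\nabla\varphi_1\ne0$ on $\overline U\setminus B_{r_1/4}(x_*)$. On this last set, $X=C\alpha\nabla\varphi_1$ satisfies $X\cdot\nabla u\ge1$.

Glue this field to the one from Step 2 by a partition of unity. The result is admissible in Lemma 7.1 on $U$, with center $\xi$ and $\delta=C\alpha$.

Where $|\varphi_1-b_*|\ge\delta_0$ we have $|u|\ge c/\alpha$, and so $(|\phi|-|u|)^+\le C\alpha\phi^2$ there. A cutoff and Poincaré's inequality now give $\int_\Omega(|\phi|-|u|)^+\le C\alpha\int_\Omega|\nabla\phi|^2$. Rescaling $\phi$, this reads
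$$\int_\Omega\big(|\phi|-|w-b|\big)^+\le C\int_\Omega|\nabla\phi|^2\qquad\text{for all }\phi\in H^1_0(\Omega).\tag{7.3}$$

**Step 4: optimality.** Let $|\tilde D|=m$, and let $\tilde\Lambda$ be the corresponding eigenvalue. Normalize its ground state as $\tilde w=w+\phi$ with $\phi\perp w$ in $L^2$. By (7.2), $0\le\tilde w\le C$. With $\mathcal Q$ as in Lemma 3.1,
$$(\tilde\Lambda-\Lambda)\int\tilde w^2=\mathcal Q(\phi)+\alpha\int(1_{\tilde D}-1_D)(\tilde w^2-b^2).$$
The spectral gap gives $\mathcal Q(\phi)\ge c\int|\nabla\phi|^2$. Since $D=\{w\le b\}$, the last integrand is at least $-C(|\phi|-|w-b|)^+$. By (7.3), the right side is therefore at least $(c-C\alpha)\int|\nabla\phi|^2$.

So $\tilde\Lambda\ge\Lambda$ for small $\alpha$. Equality forces $\tilde w=w$, and then $\tilde D=D$ a.e.

**Step 5: an admissible domain.** Write $x=(x_1,x')$. Let $\mathcal J$ be the radial solution of $-\Delta\mathcal J=\mathcal J$ on $\mathbb R^{n-1}$ with $\mathcal J(0)=1$. For small $\delta>0$, the function
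$$\varphi=\cos(\delta x_1)\,\mathcal J\big(\sqrt{1-\delta^2}\,x'\big)-\tfrac12\cos(3\delta x_1)\,\mathcal J\big(\sqrt{1-9\delta^2}\,x'\big)$$
solves $-\Delta\varphi=\varphi$. In the variables $s=\delta x_1$ and $x'$, the quotient $\varphi/\cos s$ converges smoothly to $(\frac52-2\cos^2s)\,\mathcal J(x')$ as $\delta\to0$.

The first zero of $\mathcal J$ is simple. So the nodal domain of $\varphi$ containing $0$ is a bounded Lipschitz domain $\Omega=\{|s|<\pi/2,\ |x'|<R_\delta(s)\}$, and $\varphi$ is its first eigenfunction.

In the limiting cylinder, $(\frac52\cos s-2\cos^3s)\,\mathcal J(x')$ has three critical points. One is a nondegenerate saddle at $0$, with value $\frac12$. The other two are maxima, with value $\frac53\sqrt{5/12}>1$. By symmetry and $C^2$ convergence, $\Omega$ satisfies the hypothesis for small $\delta$. ∎
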